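# PRODUCT EXPRESSIONS FOR GAUSS SUMS IN HYPERELLIPTIC ABELIAN FUNCTIONS

Claude

*Autonomous unpublished manuscript*

## 1. *Introduction*

Let $\wp(u)$ be the Weierstrass function with $\wp'^2=4\wp^3-1$, and let $\Omega\,\mathbf Z[e^{2\pi i/3}]$, $\Omega>0$, be its period lattice. Take a prime $p=\alpha\bar\alpha$ with $\alpha\equiv1 \bmod 3$. Let $\chi$ be the cubic residue character modulo $\alpha$, and $\tau(\chi)$ its Gauss sum. Let $S$ be a set of representatives of $\mathbf F_p^\times$ modulo cube roots of unity whose product is $-1$. Then

$$\Big(\prod_{s\in S}\wp(s\Omega/\alpha)\Big)^3=\frac1{\alpha^2},\tag{1.1}$$

$$\tau(\chi)=-p^{1/3}\,\alpha\prod_{s\in S}\wp(s\Omega/\alpha).\tag{1.2}$$

The first formula goes under the name of Eisenstein. The second says which cube root of $-p\alpha$ the Gauss sum is. It was conjectured by Cassels [**2**] and proved by Matthews [**10**], who also settled the quartic case.

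Grant [**5**] found an analogue of (1.1) for the curve $y^2=x^5+\frac14$. Ônishi [**14**] found analogues in genus three by means of the functions $\psi_n$, whose determinant expression is the subject of [**15**]. The determination of Gauss sums is a stated motive of this line of work (see [**13**]). However, we know of no formula of type (1.2) for a character of prime order greater than three. In this paper we prove one for every odd prime order, together with the corresponding form of (1.1).

The shape of (1.2) that generalizes is the equivalent formula

$$\tau(\bar\chi)=-\alpha\prod_{s\in S}\frac{\wp(s\Omega/\alpha)}{\wp(s\Omega/\bar\alpha)}.\tag{1.3}$$

It contains no radical, and it compares the kernels of two isogenies that pull the polarization back in the same way.

We now explain the result. Put $\mathbf e(x)=e^{2\pi ix}$. Let $\ell=2g+1$ be a prime, $\zeta=\mathbf e(1/\ell)$, $K=\mathbf Q(\zeta)$, $\mathcal O=\mathbf Z[\zeta]$ and $\lambda=1-\zeta$. For $\beta\in K$ we write $\beta_j$ for its image under $\zeta\mapsto\zeta^j$. We define $j^*$ by $jj^*\equiv1 \bmod\ell$ and $0<j^*<\ell$.

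Let $J=\mathbf C^g/\Lambda$ be the Jacobian of $y^2=x^\ell+\frac14$, with coordinates $u_j=\int x^{j-1}dx/2y$. Let $\sigma(u)$ be its sigma function, $\Theta$ its theta divisor and $E$ its Riemann form. The ring $\mathcal O$ acts by $\beta u=(\beta_1u_1,\dots,\beta_gu_g)$. The group $G=\langle\zeta\rangle$ acts freely outside the $\ell$ points of $J[\lambda]$, which we call the *fixed points*. A function $f$ has *weight* $r$ if $f(\zeta u)=\zeta^rf(u)$. A *theta function of order $m$* is $\sigma^m$ times an Abelian function whose polar divisor is at most $m\Theta$.

Let $\alpha\in\mathcal O$ satisfy $\alpha\equiv1 \bmod\lambda^2$ and have square-free norm $n>1$. Then $\mathcal O/\alpha=\mathbf Z/n$, and $\alpha$ is prime to $\bar\alpha$. Put

$$\chi=\Big(\frac{\cdot}{\alpha}\Big)_\ell,\qquad \tau(\bar\chi)=\sum_{x \bmod n}\bar\chi(x)\,\mathbf e(x/n).$$

For each prime $p\mid n$ choose representatives $S_p$ of $\mathbf F_p^\times$ modulo $\ell$-th roots of unity with product $-1$. This is possible by Wilson's theorem. Let $S$ consist of the non-zero $x\in\mathbf Z/n$ such that $x \bmod p$ lies in $S_p$ for the least prime $p\mid n$ not dividing $x$. The form $E(\alpha\,\cdot,\alpha\,\cdot)$ pairs $J[\alpha]$ and $J[\bar\alpha]$ perfectly. We choose $P\in J[\alpha]$ and $Q\in J[\bar\alpha]$ with

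$$E(\alpha P,\alpha Q)\equiv 1/n \bmod \mathbf Z .$$

The roles of $\sigma$ and $\wp$ are taken by theta functions $\theta_1,\dots,\theta_g$ and by a quotient $h=\eta_1/\eta_0$ of two theta functions of equal order. Let $Z\subset J$ be the scheme $\theta_1=\dots=\theta_g=0$. For $0\le j\le g$ let $Z_j$ be the scheme

$$\theta_1(\bar\alpha u)=\dots=\theta_j(\bar\alpha u)=\theta_{j+1}(\alpha u)=\dots=\theta_g(\alpha u)=0 .$$

For $j\ge1$ let $X_j$ be defined by the same equations with the $j$-th one left out. We call the system $(\theta_j;\eta_i)$ *admissible* for $\alpha$ if the following hold.

- (a) $\theta_j$ has weight $j$ and $(\partial\theta_j/\partial u_j)(0)\ne0$. The function $\eta_i$ has weight $i$.
- (b) The origin is the only fixed point on $Z$.
- (c) Each $Z_j$ is finite. The product $\eta_0\eta_1$ has no zero on any $Z_j\setminus\{0\}$, and finitely many zeros on each $X_j$.

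There is a single system that is admissible for all $\alpha$ (Lemma 3.2).

For a $G$-stable zero-cycle $Y=\sum n_y[y]$ we write $f\langle Y\rangle=\prod f(y)^{n_y}$, where $y$ runs over representatives of the $G$-orbits of non-fixed points. If $f$ has weight $0$, this does not depend on the representatives. Put

$$\varphi_0(u)=\frac{\prod_{\bar\alpha v=u}h(v)}{\prod_{\alpha v=u}h(v)},\qquad \varphi_j(u)=\frac{\theta_j(\alpha u)}{\theta_j(\bar\alpha u)}\quad(1\le j\le g).$$

These are Abelian functions of weight $0$. The curve $X_j$ is smooth at the origin, and we let $\nu_j$ be the order of $h$ along it there. We define

$$\Delta_0=\varphi_0\langle Z\rangle,\qquad \Delta_j=(\alpha_j/\bar\alpha_j)^{\lfloor\nu_j/\ell\rfloor}\,\varphi_j\langle X_j\cdot\operatorname{div}h\rangle,$$

$$\mathcal E=\frac1{\Delta_0\Delta_1\cdots\Delta_g}\prod_{s\in S}\frac{h(sP)}{h(sQ)}.\tag{1.4}$$

Our generalizations of (1.1) and (1.3), which are Theorems 3.3 and 5.1, read

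$$\mathcal E^{\ell}=\prod_{j=1}^g(\alpha_j/\bar\alpha_j)^{j^*},\tag{1.5}$$

$$\tau(\bar\chi)=\mu(n)\,\chi(\ell)\,\bar\alpha_1\bar\alpha_2\cdots\bar\alpha_g\;\mathcal E,\tag{1.6}$$

where $\mu$ is the Möbius function.

No root is extracted in (1.4), and (1.6) contains no undetermined constant. If $h$ and the divisors of the $\theta_j$ are defined over $K$, then each $\Delta_j$ lies in $K$. In genus one the $\Delta_j$ can be made elementary, and (1.6) becomes Matthews' theorem. In higher genus they involve points of intersection of divisors, as the products in [**5**] and [**14**] do.

For $\ell\le19$ the field $K$ has class number one, so (1.6) gives the Gauss sum of every character of order $\ell$ modulo a prime. For larger $\ell$ it gives all of them in terms of finitely many (Remark 5.5). We do not treat composite orders.

The proof computes one determinant in two ways. The Gauss sum is a quotient of two determinants of the finite Fourier transform. That transform is the change between the bases of a space of theta functions attached to $J[\alpha]$ and to $J[\bar\alpha]$. On the other hand, we can pass from $Z_0=\alpha^{-1}Z$ to $Z_g=\bar\alpha^{-1}Z$ along the curves $X_j$, and this produces (1.4).

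Several ingredients are borrowed. The use of the determinant of the Fourier transform goes back to Schur's treatment of the quadratic sum (see [**1**]). Products over orbit representatives come from Gauss's lemma, and were used in higher dimension for reciprocity laws by Grant [**6**] and Hill [**7**]. The operators in Section 2 are those of Shintani (see [**12**]). The link between Weil reciprocity and determinants of cohomology is that of Deligne [**4**].

Section 2 collects facts on theta functions, and Section 3 proves (1.5). Section 4 expresses Gauss sums by determinants, and Section 5 proves (1.6). Section 6 treats genus one and two.

We write $x\doteq y$ if $x/y$ is a positive real number times an eighth root of unity. An $\ell$-th root of unity that is $\doteq1$ equals $1$. We put $c(\beta)=\bar\beta_1\cdots\bar\beta_g$. The ring of real elements of $\mathcal O$ is $\mathcal O^+$, and $N$ is the norm from $\mathcal O^+$ to $\mathbf Z$.

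## 2. *Theta Functions with Complex Multiplication*

Let $H$ be the positive Hermitian form with imaginary part $E$, linear in the first variable. It is $G$-invariant, so it is diagonal and $H(\beta u,v)=H(u,\bar\beta v)$. Put $\xi=-(\zeta+\dots+\zeta^g)$, so that $\xi+\bar\xi=1$. If $\delta\in\mathcal O$ and $\bar\delta=-\delta$, then $\delta=\xi\delta-\overline{\xi\delta}$. Hence

$$E(\delta\omega,\omega)=2E(\xi\delta\omega,\omega)\in2\mathbf Z\qquad(\omega\in\Lambda).\tag{2.1}$$

For totally positive $b\in\mathcal O^+$ and $x\in\mathbf C^g$ put

$$T_xf(u)=e^{-\pi H(bu,x)-\frac\pi2H(bx,x)}f(u+x),\qquad s_b(\omega)=(-1)^{E(\xi b\omega,\omega)}.$$

Then $T_xT_y=e^{-\pi iE(bx,y)}T_{x+y}$, and $s_b$ is a $G$-invariant semicharacter for $E(b\,\cdot,\cdot)$. Let $\mathcal L_b$ be the line bundle whose sections are the functions $f$ with $T_\omega f=s_b(\omega)f$ for $\omega\in\Lambda$. Let $V_b$ be its space of global sections. The group $G$ acts by $f\mapsto f\circ\zeta$.

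We have $\mathcal L_b\otimes\mathcal L_{b'}=\mathcal L_{b+b'}$. By [**11**], $\dim V_b=Nb$, the higher cohomology of $\mathcal L_b$ vanishes, and $V_b$ is irreducible under the $T_x$ with $x\in b^{-1}\Lambda$.

The space $V_1$ is spanned by $\sigma$. Indeed, $s_1$ is the only $G$-invariant semicharacter with values $\pm1$, because $\lambda\Lambda$ has odd index in $\Lambda$. So $\sigma$ is a generator of $V_1$ times the exponential of a $G$-invariant polynomial of degree at most two. Such a polynomial is constant since $2g<\ell$. Thus $V_m$ is the space of theta functions of order $m$.

For $0\ne\beta\in\mathcal O$, the map $f\mapsto f\circ\beta$ identifies $\beta^*\mathcal L_b$ with $\mathcal L_{b\beta\bar\beta}$. On the latter bundle $J[\beta]$ acts by

$$U^\beta_t=s_b(\beta t)\,T_t ,$$

where $T_t$ is formed with $b\beta\bar\beta$. The invariant sections are exactly the $f\circ\beta$. This action is compatible with products of sections, and $(U^\beta_tF)\circ\zeta=U^\beta_{\zeta^{-1}t}(F\circ\zeta)$.

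**Lemma 2.1.** *Let $\beta\in\mathcal O$, $\delta=\beta-\bar\beta\neq0$ and $\beta^\circ=\xi\beta+\bar\xi\bar\beta$. For $x\in\delta^{-1}\Lambda$, every local section $f$ of $\mathcal L_b$ satisfies $f(\beta x)=\varepsilon(x)f(\bar\beta x)$, where*

$$\varepsilon(x)=s_b(\delta x)\,e^{\pi iE(b\bar\beta x,\delta x)}=e^{\pi iE(b\beta^\circ x,\delta x)} .$$

*This is a quadratic form on $J[\delta]$, written multiplicatively. If $\beta$ is prime to $\bar\beta$, its radical is contained in $J[b]$. If $\beta\equiv1\bmod\lambda^2$, then $\varepsilon=1$ on $J[\lambda]$.*

*Proof.* Apply the transformation law for $\omega=\delta x$ at $u=\bar\beta x$. The real part of the exponent vanishes because $H(b\beta x,\beta x)=H(b\bar\beta x,\bar\beta x)$. This gives the first expression, and $\xi\delta+\bar\beta=\beta^\circ$ gives the second.

By (2.1), $\varepsilon$ is $\Lambda$-periodic. Its bilinear form is $\mathbf e(E(b\beta^\circ x,\delta y))$, so its radical is killed by $b\beta^\circ$. Since $\beta^\circ\equiv\bar\beta \bmod\delta$, the assertion on the radical follows.

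If $\lambda^2\mid\delta$ and $\lambda x\in\Lambda$, then $E(b\beta^\circ x,\delta x)=E(\delta'\lambda x,\lambda x)$ with $\delta'=\bar\delta b\beta^\circ/\lambda\bar\lambda$. This is even by (2.1). ∎

Taking $\beta=\zeta$ and $b=1$ gives a non-degenerate quadratic form on $J[\lambda]\cong\mathbf Z/\ell$. We deduce the following.

**Lemma 2.2.** *Let $x_1$ generate $J[\lambda]$. There is $\kappa\not\equiv0\bmod\ell$ such that the fibre of $\mathcal L_m$ at $ix_1$ has weight $\kappa mi^2$ for all integers $m>0$ and $i$.*

Let $\beta\ne0$ be prime to $\bar\beta$, and put $\gamma=\beta/\bar\beta$. We define an operator $R_\beta$ on $V_b$ by

$$(R_\beta f)\circ\bar\beta=\sum_{t\in J[\bar\beta]}U_t^{\bar\beta}(f\circ\beta),\quad\text{that is,}\quad R_\beta f=\sum_{\omega\in\Lambda/\bar\beta\Lambda}s_b(\omega)\,T_\omega(f\circ\gamma).\tag{2.2}$$

It commutes with $G$. We put $W_\beta=c(\beta)^{-1}R_\beta$.

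**Lemma 2.3.** *If $\beta\ne\bar\beta$ and $b$ is prime to $2$, then $\operatorname{Tr}R_\beta\doteq c(\beta)$. In particular the trace is not zero.*

*Proof.* Give $J$ total measure $1$, and give $V_b$ the inner product $\int_J f\bar f'e^{-\pi H(bu,u)}du$. The $U_t^{\bar\beta}$ are unitary, and $f\mapsto f\circ\bar\beta$ is an isometry. Hence

$$(R_\beta f,f)=N(\beta\bar\beta)\,(f\circ\beta,f\circ\bar\beta).$$

We sum over an orthonormal basis. Unfolding the reproducing formula of the Fock space shows that the reproducing kernel of $V_b$ is

$$k(u,v)=Nb\sum_{\omega\in\Lambda}s_b(\omega)\,e^{-\pi H(bu,\omega)-\frac\pi2H(b\omega,\omega)+\pi H(b(u+\omega),v)}.$$

Therefore

$$\operatorname{Tr}R_\beta=N(\beta\bar\beta)\int_Jk(\beta w,\bar\beta w)\,e^{-\pi H(b\bar\beta w,\bar\beta w)}dw .$$

Write $\omega=-\delta x$ and $w=x+z$. The terms linear in $z$ cancel, and the term of $\omega$ in the integrand becomes

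$$Nb\cdot\varepsilon(x)\,e^{-\pi H(b(1-\gamma)\bar\beta z,\bar\beta z)}.$$

Since $\operatorname{Re}(1-\gamma_j)>0$, we may unfold and integrate over $z\in\mathbf C^g$. We obtain

$$\operatorname{Tr}R_\beta=\frac{c(\beta)}{\prod_j(\bar\beta_j-\beta_j)}\sum_{x\in J[\delta]}\varepsilon(x).$$

The denominator is a power of $i$ times a real number. The radical of $\varepsilon$ has odd order by Lemma 2.1. On it $\varepsilon$ is an even character, hence trivial. By Milgram's formula, the Gauss sum of a non-degenerate quadratic form on a finite abelian group is an eighth root of unity times the square root of the order. So the last sum is $\doteq1$. ∎

**Proposition 2.4.** *Let $b$ be prime to $2$. Let $\beta,\beta'\equiv1\bmod\lambda^2$ be prime to $b$, and let each be prime to its own conjugate. If $\beta'\equiv\beta\bmod b$, then on $V_b$ we have $W_{\beta'}=tW_\beta$ with a scalar $t\doteq1$.*

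*Proof.* For $y\in2b^{-1}\Lambda$, formula (2.2) gives $R_\beta T_{\beta y}=T_{\bar\beta y}R_\beta$. Now $(\beta'-\beta)y\in2\Lambda$, and $T_{x+2\omega}=T_x$ on $V_b$ for $x\in b^{-1}\Lambda$ and $\omega\in\Lambda$. So $R_{\beta'}$ satisfies the same relations as $R_\beta$.

The points $\beta y$ cover $J[b]$, and so do the points $\bar\beta y$. By Schur's lemma $R_\beta$ and $R_{\beta'}$ are linearly dependent. Finally $R_{\zeta\beta}f=R_\beta(f\circ\zeta^2)$, and $\zeta\beta$ is not real because $\beta\equiv1\bmod\lambda^2$. The assertion follows from Lemma 2.3 for $\zeta\beta$ and $\zeta\beta'$. ∎

## 3. *A Generalization of the Formula of Eisenstein*

We denote the order of $\theta_j$ by $m_j$.

**Lemma 3.1.** *For an admissible system the following hold.*

1. *The origin is the only fixed point of $Z_j$, and it is a reduced point.*
2. *$X_j$ is a complete intersection curve. It is smooth at the origin with local parameter $u_j$, and $\nu_j\equiv j^*\bmod\ell$.*
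3. *On $X_j$ the function $\varphi_j$ is a unit at each fixed point. Its value is $\alpha_j/\bar\alpha_j$ at the origin and $1$ at the others.*

*Proof.* By its weight, the linear term of $\theta_i$ is a non-zero multiple of $u_i$. Both $\alpha$ and $\bar\alpha$ act trivially on $J[\lambda]$. With (b), this gives (1).

Since $X_j$ meets an ample divisor in the finite scheme $Z_j$, it is a curve. The statements at the origin follow from the linear terms, and $j\nu_j\equiv1$ because $h$ has weight $1$.

At any other fixed point of $X_j$, the function $\theta_j$ does not vanish, by (b). There $\varphi_j=1$ by Lemma 2.1. ∎

We call $(m_1,\dots,m_g)$ *suitable* if for each $i\not\equiv0 \bmod \ell$ there is $j$ with $\kappa m_ji^2\equiv j\bmod\ell$. The orders of an admissible system are suitable, by (b) and Lemma 2.2. Any tuple with $\kappa jm_j\equiv1\bmod\ell$ for all $j$ is suitable.

**Lemma 3.2.** *If $(m_j)$ is suitable and all $m_j$ are large, there is a system with these orders that is admissible for every $\alpha$.*

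*Proof.* For large $m$, the space $V_m$ maps onto the sections of $\mathcal L_m$ over any $G$-orbit. It also maps onto the sections over the first-order neighbourhood of $J[\lambda]$. We take the parts of weight $r$. It follows that each of the following defines a proper subspace of the theta functions of order $m$ and weight $r$:

- vanishing at a given non-fixed point;
- vanishing at $ix_1$, when $\kappa mi^2\equiv r$;
- vanishing of the coefficient of $u_r$, when $1\le r\le g$.

Choose $\theta_1,\dots,\theta_g$ in turn, subject to (a) and non-zero at every fixed point where Lemma 2.2 allows it. At each step we also require that $\theta_j(\alpha u)$ and $\theta_j(\bar\alpha u)$ vanish identically on no component of the intersections formed from the earlier functions. Then choose $\eta_0$ and $\eta_1$ of large order so that (c) holds. As $\alpha$ varies, each choice has to avoid only countably many proper subspaces. ∎

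We fix representatives for the non-fixed $G$-orbits of each $Z_j$. For $0<j<g$ they are arbitrary. For $Z_0=\alpha^{-1}Z$ and $Z_g=\bar\alpha^{-1}Z$ we first choose representatives $z$ for $Z\setminus\{0\}$. In $Z_0$ we then take the points $sP$ with $s\in S$, and all points of each $\alpha^{-1}z$. In $Z_g$ we take the points $sQ$ and all points of each $\bar\alpha^{-1}z$. With these choices (1.4) becomes

$$\mathcal E=\frac{h\langle Z_0\rangle}{h\langle Z_g\rangle\,\Delta_1\cdots\Delta_g}=\prod_{j=1}^g\mathcal E_j,\qquad \mathcal E_j=\frac{h\langle Z_{j-1}\rangle}{h\langle Z_j\rangle\,\Delta_j}.\tag{3.1}$$

**Theorem 3.3.** *For every admissible system we have $\mathcal E^\ell=\prod_{j=1}^g(\alpha_j/\bar\alpha_j)^{j^*}$.*

*Proof.* The functions $\varphi_j$ and $h^\ell$ descend to $X_j/G$. On the normalization of each component their divisors are disjoint, by (c) and Lemma 3.1. We apply Weil's reciprocity law there. We then multiply the results, counting each component with its multiplicity in $X_j$.

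The divisor of $\varphi_j$ on $X_j$ is $Z_{j-1}-Z_j$, and the quotient map is étale outside the fixed points. At the image of the origin, $h^\ell$ has order $\nu_j$. The other fixed points contribute nothing, because $\varphi_j=1$ there. Hence

$$\big(h\langle Z_{j-1}\rangle/h\langle Z_j\rangle\big)^\ell=(\alpha_j/\bar\alpha_j)^{\nu_j}\,\varphi_j\langle X_j\cdot\operatorname{div}h\rangle^\ell .$$

Since $\nu_j=\ell\lfloor\nu_j/\ell\rfloor+j^*$, this says $\mathcal E_j^\ell=(\alpha_j/\bar\alpha_j)^{j^*}$. ∎

**Lemma 3.4.** *Fix $\alpha$ and an admissible system. Then $\mathcal E$ does not depend on $\eta_0,\eta_1$. For all large integers $d_1,\dots,d_g$ there is an admissible system with orders $m_j+\ell^2d_j$ and the same $\mathcal E$.*

*Proof.* If $h'$ is another choice, then $h'/h$ descends to $X_j/G$. Its order at the image of the origin is $(\nu_j'-\nu_j)/\ell$. Weil reciprocity for $h'/h$ and $\varphi_j$ says exactly that $\mathcal E_j$ is unchanged.

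For the second assertion we change one $\theta_i$ at a time. Take a general theta function $\vartheta$ of weight $0$ and order $\ell d_i$. By Lemma 2.2 it vanishes at no fixed point. Replace $\theta_i$ by $\theta_i\vartheta^\ell$. As in Lemma 3.2, the new $Z_j$ are finite, and we can choose $\eta_0,\eta_1$ so that the new system is admissible. The same $\eta_0,\eta_1$ then serve for the old system.

The expression (3.1) is multiplicative in $\theta_i$. So $\mathcal E$ is multiplied by $\mathcal E_\vartheta^\ell$, where $\mathcal E_\vartheta$ is formed with $\vartheta$ in place of $\theta_i$ and without the powers of $\alpha_j/\bar\alpha_j$. In $\mathcal E_\vartheta$, the curves of index $j\ne i$ contain no fixed point. On the curve of index $i$, the function $\vartheta(\alpha u)/\vartheta(\bar\alpha u)$ equals $1$ at every fixed point, including the origin. The proof of Theorem 3.3 therefore gives $\mathcal E_\vartheta^\ell=1$. ∎

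## 4. *Determinant Expression of Gauss Sums*

For a finite-dimensional $G$-module $V$, let $V^{(r)}$ be its part of weight $r$, and put

$$\mathcal D(V)=\det V^{(1)}\otimes(\det V^{(0)})^{-1}.$$

We write $V(w)$ for $V$ with all weights raised by $w$. From now on, identifications of determinant lines are needed only up to sign.

Let $M$ be a finite $G$-set with exactly one fixed point $0$, and let $S$ represent its other orbits. Let $F(M)$ be the space of functions on $M$. Let $\iota$ be the function of weight $1$ on $M\setminus\{0\}$ that equals $1$ on $S$. Multiplication by $\iota$ raises weights by one on $F(M\setminus\{0\})\otimes V$. Its determinant therefore gives an identification

$$\mathcal D(F(M)\otimes V)=\mathcal D(\delta_0\otimes V)=\mathcal D(V),\tag{4.1}$$

where $\delta_y$ denotes the characteristic function of $y$.

The restrictions of $\iota^r$ to the orbits $Gs$ form a basis of $F(M)^{(r)}$, to which $\delta_0$ is added when $r=0$. For an equivariant isomorphism $\Phi:F(M)\to F(M')$ between two such spaces, let $\Phi_r$ be its determinant in weight $r$ with respect to these bases.

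**Lemma 4.1.** *Let $B:V\to V'$ be an equivariant isomorphism. Under (4.1),*

$$\mathcal D(\Phi\otimes B)=\pm\prod_{r\bmod\ell}(\Phi_{1-r}/\Phi_{-r})^{\dim V^{(r)}}\cdot\mathcal D(B).$$

*Proof.* The part of weight $i$ is $\bigoplus_rF(M)^{(i-r)}\otimes V^{(r)}$. The determinant on it is

$$\pm\prod_r\Phi_{i-r}^{\dim V^{(r)}}\cdot(\det B)^{\#S}\cdot\det(B|V^{(i)}).$$

We divide the case $i=1$ by the case $i=0$. ∎

If $V$ is the sum of a multiple of the regular representation and one trivial representation, the product in the lemma telescopes to $\Phi_1/\Phi_0$.

Let $\rho\in\mathbf Z/n$ be the class of $\zeta$ modulo $\alpha$. From now on $M$ and $M'$ denote $\mathbf Z/n$ with $\zeta$ acting by $\rho$ and by $\rho^{-1}$, respectively. Both carry the set $S$ of the Introduction, and $\iota$, $\iota'$ are the corresponding functions. The maps $x\mapsto xP$ and $x\mapsto xQ$ identify $M$ with $J[\alpha]$ and $M'$ with $J[\bar\alpha]$.

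The formula $f\mapsto\sum_yf(y)\,\mathbf e(xy/n)$ defines equivariant isomorphisms

$$\Phi:F(M')\to F(M),\qquad\Phi':F(M)\to F(M').$$

We put $\Gamma=\Phi_1/\Phi_0$ and $\Gamma'=\Phi'_1/\Phi'_0$.

Gauss's lemma says that $\prod_{s\in S}\iota(as)=\chi(a)$ for $a$ prime to $n$. For prime $n$ this is classical. The general case follows from the definition of $S$, since each prime factor of $n$ is $\equiv1\bmod\ell$. Let $\Phi'[a]$ be the transform $F(M)\to F(M')$ with kernel $\mathbf e(a^{-1}xy/n)$. Since $\iota'=\iota^{-1}$, we get

$$\Phi'[a]_r=\pm\chi(a)^r\,\Phi'_r.\tag{4.2}$$

**Proposition 4.2.** *We have $\Gamma=\pm\bar\chi(\ell)\,\tau(\bar\chi)/n$.*

*Proof.* Let first $n=p=k\ell+1$ be a prime. Let $\nu$ run over the characters of $\mathbf F_p^\times$ with $\nu^k=1$, and fix a character $\psi$ with $\psi(\rho)=\zeta^{-1}$. Then $\psi^k=\bar\chi$.

The $\psi\nu$ form a basis of $F(M')^{(1)}$, and $\Phi(\psi\nu)=\tau(\psi\nu)\overline{\psi\nu}$. Because $\prod_{s\in S}s=-1$, the determinants of $(\psi\nu(s))$ and $(\overline{\psi\nu}(s))$ agree up to sign. Hence $\Phi_1=\pm\prod_\nu\tau(\psi\nu)$.

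In weight $0$ we use the basis formed by $\delta_0$, the constant $1$ and the $\nu\ne1$. Since $\Phi\delta_0=1$ and $\Phi1=p\delta_0$, we get $\Phi_0=\pm p\prod_{\nu\ne1}\tau(\nu)$.

The Davenport–Hasse product formula (see [**1**]) states that

$$\prod_\nu\tau(\psi\nu)=\psi(k)^{-k}\,\tau(\psi^k)\prod_{\nu\ne1}\tau(\nu).$$

Since $\psi(k)^{-k}=\chi(k)=\bar\chi(\ell)$, the assertion follows for primes.

In general, $\Phi$ is the tensor product over $p\mid n$ of the transforms with kernels $\mathbf e(a_pxy/p)$, where $a_pn/p\equiv1\bmod p$. The computation above holds for these kernels, with the Gauss sums formed from $\mathbf e(a_px/p)$. The set $S$ was defined so that its function $\iota$ is the one obtained by iterating (4.1). By Lemma 4.1, $\Gamma$ is the product of the quotients for the primes $p$. The Gauss sum $\tau(\bar\chi)$ factors in the same way. ∎

## 5. *A Generalization of the Formula of Cassels and Matthews*

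**Theorem 5.1.** *Let $\ell=2g+1$ be an odd prime, and let $\alpha\equiv1\bmod\lambda^2$ have square-free norm $n>1$. For every admissible system,*

$$\sum_{x\bmod n}\bar\chi(x)\,\mathbf e(x/n)=\mu(n)\,\chi(\ell)\,\frac{\bar\alpha_1\cdots\bar\alpha_g}{\Delta_0\Delta_1\cdots\Delta_g}\prod_{s\in S}\frac{h(sP)}{h(sQ)}.$$

Write $c=c(\alpha)$, so that $c\bar c=n$. We have to prove that the number

$$D=\frac{\mu(n)\,\chi(\ell)\,c\,\mathcal E}{\tau(\bar\chi)}$$

equals $1$.

**Lemma 5.2.** *We have $D^\ell=1$.*

*Proof.* By Stickelberger's theorem (see [**1**]), the element $(\mu(n)\tau(\bar\chi))^\ell$ of $\mathcal O$ generates the same ideal as $\prod_{a=1}^{\ell-1}\alpha_a^{a^*}$. All conjugates of both have absolute value $n^{\ell/2}$, so their quotient is a root of unity. The first is $\equiv1\bmod\ell$, as one sees by expanding the $\ell$-th power. The second is $\equiv1\bmod\lambda^2$. Hence they are equal. By Theorem 3.3, the second is $(c\,\mathcal E)^\ell$. ∎

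For an equivariant coherent sheaf $\mathcal F$ on $J$, let $d_r(\mathcal F)$ be the determinant of the part of weight $r$ of its cohomology. Put $\mathcal D(\mathcal F)=d_1(\mathcal F)\otimes d_0(\mathcal F)^{-1}$. These lines are multiplicative in exact sequences, compatibly up to sign with exact $3\times3$ diagrams [**9**].

For $I\subset\{1,\dots,g\}$ put $m_I=\sum_{j\in I}m_j$ and $w_I=\sum_{j\in I}j$. Choose $b\in\mathcal O^+$ such that every $b_I=b-m_I$ is totally positive and prime to $2\alpha$. In the last step of the proof we shall arrange that such a $b$ exists. Put $\mathcal L=\mathcal L_{b\alpha\bar\alpha}$.

The equations of $Z_j$ give an equivariant Koszul resolution of $\mathcal L|Z_j$. Its terms are $\bigoplus_{\#I=i}\mathcal L_{b_I\alpha\bar\alpha}(w_I)$. *These terms do not depend on $j$*, although the differentials do. So each $\mathcal D(\mathcal L|Z_j)$ is identified with the one line

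$$\mathbf D=\bigotimes_I\mathcal D\big(V_{b_I\alpha\bar\alpha}(w_I)\big)^{(-1)^{\#I}}.$$

On $Z_j\setminus\{0\}$, multiplication by $h$ maps the sections of weight $0$ isomorphically onto those of weight $1$. The fibre at the origin has weight $0$ and is trivialized by evaluation at $u=0$. The determinant of $h$ and this trivialization define a non-zero element of $\mathcal D(\mathcal L|Z_j)$. We call its image $e_j\in\mathbf D$, and we compute $e_0/e_g$ in two ways.

**Proposition 5.3.** *We have $e_{j-1}=\pm(\alpha_j/\bar\alpha_j)\,\Delta_j\,e_j$.*

*Proof.* Write $X=X_j$ and $\mathcal M=\mathcal L_{(b-m_j)\alpha\bar\alpha}(j)|X$. The Koszul complex of the $g-1$ equations of $X$ identifies $\mathbf D$ with $\mathcal D(\mathcal L|X)\otimes\mathcal D(\mathcal M)^{-1}$. The two identifications to be compared then come from the injections

$$f=\theta_j(\alpha u),\quad f'=\theta_j(\bar\alpha u):\ \mathcal M\to\mathcal L|X .$$

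Let $\mathcal L^0\subset\mathcal L|X$ be the invertible subsheaf of sections vanishing at the origin. Both $f$ and $f'$ map into $\mathcal L^0$, and they are isomorphisms onto it near the origin. The fibre at the origin contributes equally to $e_{j-1}$ and $e_j$. So we may work in $\mathcal D(\mathcal L^0)\otimes\mathcal D(\mathcal M)^{-1}$.

Let $\mathcal N$ be the bundle of which $\eta_0,\eta_1$ are sections, and let $Y_i\subset X$ be the finite scheme $\eta_i=0$. Since $X$ is Cohen–Macaulay, for $\mathcal F=\mathcal L^0$ or $\mathcal M$ we have exact sequences

$$0\to\mathcal F\otimes\mathcal N^{-1}(i)\xrightarrow{\ \eta_i\ }\mathcal F\to\mathcal F|Y_i\to0 .$$

They give $d_i(\mathcal F)=d_0(\mathcal F\otimes\mathcal N^{-1})\otimes d_i(\mathcal F|Y_i)$ for $i=0,1$. Hence, independently of $f$ and $f'$,

$$\frac{\mathcal D(\mathcal L^0)}{\mathcal D(\mathcal M)}=\frac{d_1(\mathcal L^0|Y_1)}{d_1(\mathcal M|Y_1)}\otimes\Big(\frac{d_0(\mathcal L^0|Y_0)}{d_0(\mathcal M|Y_0)}\Big)^{-1}.$$

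By (c), the map $f:\mathcal M|Y_i\to\mathcal L^0|Y_i$ is an isomorphism, and $\eta_i$ is invertible on $Z_{j-1}\setminus\{0\}$. So the square formed by $f$ and $\eta_i$ has an acyclic total complex. Its determinant in weight $i$ can be trivialized by $\det(f|Y_i)$ or by the determinant of $\eta_i$ on $Z_{j-1}\setminus\{0\}$, and the two agree up to sign.

Dividing the case $i=1$ by the case $i=0$, we see that $e_{j-1}$ corresponds to

$$\det\big(f\,|\,(\mathcal M|Y_1)^{(1)}\big)\big/\det\big(f\,|\,(\mathcal M|Y_0)^{(0)}\big).$$

The same holds for $e_j$ with $f'$ in place of $f$. Since $f=\varphi_jf'$, the ratio $e_{j-1}/e_j$ is, up to sign, the same quotient of determinants for multiplication by $\varphi_j$.

We evaluate this quotient orbit by orbit. The free orbits give $\varphi_j\langle X\cdot\operatorname{div}h\rangle$. The non-zero fixed points give $1$, by Lemma 3.1.

At the origin, let $a_i$ be the order of $\eta_i$ on $X$, so that $\nu_j=a_1-a_0$. The stalk of $\mathcal M|Y_i$ has the basis $1,u_j,\dots,u_j^{a_i-1}$, of weights $j,2j,\dots,a_ij$. Its part of weight $i$ has dimension $a_0/\ell$ for $i=0$, and $(a_1-j^*)/\ell+1$ for $i=1$. So the origin gives $(\alpha_j/\bar\alpha_j)^{\lfloor\nu_j/\ell\rfloor+1}$. ∎

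**Proposition 5.4.** *We have $D=\pm D(\alpha,b)$, where*

$$D(\alpha,b)=\prod_I\left(\frac{\chi(b_I)^{Nb_I}}{\mathcal D\big(W_\alpha\,|\,V_{b_I}(w_I)\big)}\right)^{(-1)^{\#I}}.$$

*Proof.* Write $U=U^\alpha$ and $U'=U^{\bar\alpha}$. Let $V$ be a module under $J[\alpha]\rtimes G$. Let $\varpi$ act by the scalar $\iota'(y)$ on the eigenspace $U_P=\mathbf e(y/n)$, for each $y\neq0$. This is an automorphism of the complement of the invariants $V^{J[\alpha]}$, and it raises weights by one. Its determinant defines an isomorphism

$$\Psi:\mathcal D(V^{J[\alpha]})\to\mathcal D(V).$$

Since $\varpi$ lies in the group algebra of $J[\alpha]$, the map $\Psi$ is compatible with exact sequences. We define $\Psi'$ in the same way from $U'_Q$ and $\iota$.

The global sections of the Koszul resolution of $\mathcal L|Z_0$ form an exact sequence of $J[\alpha]\rtimes G$-modules. Its invariants form the corresponding sequence for $\mathcal L_b|Z$. The same holds for $Z_g$ and $J[\bar\alpha]$. We thus obtain two isomorphisms

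$$\Psi,\Psi':\ \mathcal D(\mathcal L_b|Z)=\bigotimes_I\mathcal D(V_{b_I}(w_I))^{(-1)^{\#I}}\longrightarrow\mathbf D .$$

Each can be computed either on the finite schemes or on the spaces of theta functions.

*Computation on the finite schemes.* Over a free orbit $Gz\subset Z$, restriction to the representative $z$ identifies the sections of weight $0$ with those of weight $1$. These identifications, and evaluation at the origin, define an element $e\in\mathcal D(\mathcal L_b|Z)$.

Over $\alpha^{-1}(Gz)$, the sections of each weight are likewise identified with all sections over $\alpha^{-1}z$. These form a free $\mathbf C[J[\alpha]]$-module, whose rank $n_z$ is the multiplicity of $z$ in $Z$. On the complement of its invariants, $\varpi$ has determinant $\prod_{y\ne0}\iota'(y)^{n_z}=1$. On the whole module, $h$ has determinant $\prod_{\alpha v=z}h(v)^{n_z}$.

Over $J[\alpha]$, we identify a section $f$ with the function $x\mapsto(U_{xP}f)(0)$ on $M$. Then $U_P$ is translation by $1$. Hence $\Phi$ carries multiplication by $\iota'$ into $\varpi$, and it carries $\delta_0$ into the invariant section $1$. So on this fibre $\Psi$ gives $\Gamma$ times the element defined by $\iota$. The element defined by $h$ is $\prod_sh(sP)$ times the one defined by $\iota$.

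Combining these, and arguing in the same way for $\bar\alpha$, we get

$$\Psi(e)=\pm\frac{\Gamma}{h\langle Z_0\rangle}\,e_0,\qquad\Psi'(e)=\pm\frac{\Gamma'}{h\langle Z_g\rangle}\,e_g.\tag{5.1}$$

*Computation on theta functions.* Let $a=b_I$. We also regard $a$ as a unit of $\mathbf Z/n=\mathcal O/\alpha$. By the choice of $P$ and $Q$, on $V_{a\alpha\bar\alpha}$ we have

$$U_PU'_Q=\mathbf e(-a/n)\,U'_QU_P .$$

So each of the two groups permutes the eigenspaces of the other simply transitively. We obtain equivariant isomorphisms

$$A:F(M')\otimes V_a\to V_{a\alpha\bar\alpha},\qquad\delta_y\otimes f\mapsto U'_{-a^{-1}yQ}(f\circ\alpha),$$

$$A':F(M)\otimes V_a\to V_{a\alpha\bar\alpha},\qquad\delta_y\otimes f\mapsto U_{a^{-1}yP}(f\circ\bar\alpha).$$

The images of $\delta_y\otimes V_a$ are the eigenspaces for $\mathbf e(y/n)$ of $U_P$ and of $U'_Q$, respectively. Hence $\Psi=\mathcal D(A)$ and $\Psi'=\mathcal D(A')$ under (4.1). By (2.2),

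$$A'(\delta_y\otimes R_\alpha f)=\sum_x\mathbf e(a^{-1}xy/n)\,A(\delta_x\otimes f).$$

So $R_\alpha$ is invertible and $A^{-1}A'=\Phi'[a]\otimes R_\alpha^{-1}$.

Let $v_{I,r}$ be the dimension of $V_{b_I}(w_I)^{(r)}$. By Lemma 4.1 and (4.2), on the factor of index $I$ we have

$$\frac{\Psi'}{\Psi}=\pm\prod_r\Big(\frac{\Phi'_{1-r}}{\Phi'_{-r}}\Big)^{v_{I,r}}\cdot c^{\,v_{I,0}-v_{I,1}}\cdot\frac{\chi(b_I)^{Nb_I}}{\mathcal D(W_\alpha\,|\,V_{b_I}(w_I))}.$$

The sum $\sum_I(-1)^{\#I}v_{I,r}$ is the dimension of $H^0(\mathcal L_b|Z)^{(r)}$. As $Z$ consists of the reduced origin and free orbits, this dimension is the same for all $r\ne0$, and is larger by one for $r=0$. The alternating product over $I$ is therefore

$$\Psi'=\pm\,\Gamma'\,c\,D(\alpha,b)\,\Psi.\tag{5.2}$$

*Comparison.* Proposition 5.3 gives $e_0=\pm(\bar c/c)\,\Delta_1\cdots\Delta_g\,e_g$. We insert this and (5.1) into (5.2), and use (3.1). The result is

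$$\mathcal E=\pm D(\alpha,b)\,\Gamma\,\bar c .$$

By Proposition 4.2, $\Gamma\bar c=\pm\bar\chi(\ell)\tau(\bar\chi)/c$. This proves the assertion. ∎

*Proof of Theorem 5.1.* By Lemma 5.2 it is enough to show that $D\doteq1$. We use the fact that $D$ does not depend on $b$.

By Lemma 3.4 we may assume that the $m_j$ are large enough for Lemma 3.2. We may also assume that they are divisible by every prime $q\le g2^g$ other than $\ell$.

Put $\pi_0=\zeta+\zeta^{-1}-2=-\lambda\bar\lambda$. We call $b=m+\pi_0$, with $m\in\mathbf Z$, *good* if each $b_I$ is totally positive, prime to $2$, and not divisible by $\lambda^3$.

Given finitely many primes $q\ne\ell$, there is a good $b$ with all $b_I$ prime to them. Indeed, for $q\le g2^g$ we take $m\equiv0\bmod q$, so that $b_I\equiv\pi_0\bmod q$. For larger $q$, at most $g2^g$ classes of $m$ modulo $q$ are excluded. The condition at $\lambda$ is automatic if $g\ge2$. If $g=1$ we choose $m$ with $3\nmid m(m-m_1)$. Finally we take $m$ large.

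Choose a good $b$ with all $b_I$ prime to $\alpha$. Then choose a good $b'$ such that $\prod b'_I$ and $\prod b_I$ have no common prime factor other than $\lambda$. By the theorem on primes in ray classes, there is a prime element $\alpha'$ of degree one with

$$\alpha'\equiv\alpha\bmod\ell^2\textstyle\prod_Ib_I,\qquad\alpha'\equiv1\bmod b'_I\ \text{ for all }I .$$

These congruences are compatible, because $\alpha\equiv1\bmod\lambda^2$ and $\lambda^3\nmid b'_I$.

We use the power reciprocity law ([**3**], Exercise 2). For $a$ prime to $\alpha$, it reads

$$\Big(\frac a\alpha\Big)_\ell=\Big(\frac\alpha a\Big)_\ell\,(\alpha,a)_\lambda .\tag{5.3}$$

Here the prime $\lambda$ is left out of the first symbol on the right, and $(\ ,\ )_\lambda$ is the Hilbert symbol, suitably normalized. Local units that are $\equiv1\bmod\ell^2$ are $\ell$-th powers. So (5.3) gives $(b_I/\alpha)_\ell=(b_I/\alpha')_\ell$. Together with Proposition 2.4, this yields

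$$D(\alpha,b)\doteq D(\alpha',b).$$

By Lemma 3.2 there is an admissible system for $\alpha'$ with the orders $m_j$. Applying Proposition 5.4 to it twice, we get $D(\alpha',b)=\pm D(\alpha',b')$. Therefore $D\doteq D(\alpha',b')$.

By Proposition 2.4 with $\beta=1$, the operator $W_{\alpha'}$ on $V_{b'_I}$ is a scalar $\doteq1$. Write $(\alpha',x)_\lambda=\zeta^{[x]}$ with $[x]\in\mathbf Z/\ell$. By (5.3), it remains to prove that

$$\sum_I(-1)^{\#I}\,Nb'_I\cdot[b'_I]=0.\tag{5.4}$$

The Hilbert symbol of two units that are $\equiv1$ modulo $\lambda^i$ and $\lambda^j$ is trivial when $i+j>\ell$ (loc. cit.). Since $\alpha'\equiv1\bmod\lambda^2$, the homomorphism $[\,\cdot\,]$ vanishes on the units $\equiv1\bmod\lambda^{2g}$. In particular it vanishes on the rational integers prime to $\ell$.

The logarithm identifies the local units $\equiv1\bmod\lambda^2$ with the ideal $(\lambda^2)$. Also $\lambda^{2g}$ divides $\pi_0^i/i$ for $i\ge g$. Expanding $\log(1+\pi_0/x)$, we find constants $c_i\in\mathbf Z/\ell$ such that

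$$[x+\pi_0]=\sum_{i=1}^{g-1}c_i\,x^{-i}\qquad(x\in\mathbf Z,\ \ell\nmid x).$$

Since $N(x+\pi_0)\equiv x^g\bmod\ell$, we get

$$N(x+\pi_0)\cdot[x+\pi_0]=\sum_{i=1}^{g-1}c_i\,x^{g-i}.$$

This also holds when $\ell\mid x$, as both sides then vanish. So the left side of (5.4) is a $g$-fold difference of a polynomial of degree less than $g$, and it is zero. Hence $D=1$. ∎

**Remark 5.5.** Let $\mathfrak p$ be a prime of $K$ above $p\equiv1\bmod\ell$, with residue character $\chi_{\mathfrak p}$. The units of $\mathcal O$ map onto $(\mathcal O/\lambda^2)^\times$. So if $\mathfrak p$ is principal, it has a generator $\equiv1\bmod\lambda^2$, and Theorem 5.1 gives $\tau(\bar\chi_{\mathfrak p})$.

In general, fix in each ideal class two primes of degree one with different norms prime to $\ell$. For one of these primes $\mathfrak q$, of norm $q\ne p$, we have $\mathfrak p\mathfrak q=(\alpha)$ with $\alpha\equiv1\bmod\lambda^2$. Theorem 5.1 then evaluates

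$$\bar\chi_{\mathfrak p}(q)\,\bar\chi_{\mathfrak q}(p)\,\tau(\bar\chi_{\mathfrak p})\,\tau(\bar\chi_{\mathfrak q}),$$

in which $\tau(\bar\chi_{\mathfrak q})$ belongs to a fixed finite list.

## 6. *The Cases of Genus One and Two*

Let $\ell=3$ and $n=p$. We rescale $u$ so that $\wp$ is the function of the Introduction. The system $\theta_1=\sigma$, $\eta_0=\sigma^3$, $\eta_1=\sigma^3\wp$ is admissible, because the zeros of $\wp$ are the non-zero fixed points. We have $\Delta_0=1$, $\nu_1=-2$ and $\Delta_1=\bar\alpha/\alpha$. So Theorem 5.1 says that

$$\tau(\bar\chi)=-\chi(3)\,\alpha\prod_{s\in S}\frac{\wp(sP)}{\wp(sQ)} .$$

The points $\Omega/\alpha$ and $\Omega/\bar\alpha$ pair to $a/p$, where $a=\pm(\alpha^2-\bar\alpha^2)/\sqrt{-3}$. Cubic reciprocity gives $\chi(\bar\alpha)=1$, so $\chi(a)=\chi(3)$. We take $aP=\Omega/\alpha$ and $Q=\Omega/\bar\alpha$. Then Gauss's lemma turns the last formula into (1.3). Taking complex conjugates and using (1.1), we recover Matthews' formula (1.2).

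Let $\ell=5$, and put $\wp_{ij}=-\partial^2\log\sigma/\partial u_i\partial u_j$. For every $\alpha$ we may take

$$\theta_1=\sigma,\qquad\theta_2=\sigma^3\,(\wp_{11}\wp_{22}-\wp_{12}^2).$$

Indeed, $\sigma=u_1-\frac13u_2^3+\cdots$ gives $\theta_2=2u_2+\cdots$, so (a) holds.

On $\Theta$ we have $\theta_2=-(\sigma_2^2\sigma_{11}-2\sigma_1\sigma_2\sigma_{12}+\sigma_1^2\sigma_{22})$, where subscripts denote derivatives. This vanishes exactly where the Gauss map of $\Theta$ ramifies, that is, at the six Weierstrass points. So $Z$ consists of the origin and one orbit of half periods. Hence (b) holds, and $Z_0$ and $Z_2$ are finite.

Suppose that $Z_1$ were infinite. Then $\theta_2(\alpha u)$ would vanish on the irreducible curve $\bar\alpha^{-1}\Theta$, and hence on its $n$ distinct translates by $J[\alpha]$. Comparing divisor classes would give $n\le3$, which is false.

Thus, for a prime $\alpha\equiv1\bmod\lambda^2$ of degree one and any $h=\eta_1/\eta_0$ satisfying (a) and (c), the quintic Gauss sum is

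$$\tau(\bar\chi)=-\chi(5)\,\frac{\bar\alpha_1\bar\alpha_2}{\Delta_0\Delta_1\Delta_2}\prod_{s\in S}\frac{h(sP)}{h(sQ)} .$$

Here $\Delta_0$ is the value of $\varphi_0$ at one non-zero half period on $\Theta$. The factors $\Delta_1$ and $\Delta_2$ are formed on the curves $\theta_2(\alpha u)=0$ and $\sigma(\bar\alpha u)=0$, respectively.
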